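\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{conjecture}{Conjecture}

\title[Eigenvalues and the semiclassical zeta function]{Laplace eigenvalues and zeros of the semiclassical zeta function in negative curvature}
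\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gutzwiller--Voros zeta function of a closed negatively curved manifold is built from its closed geodesics. Its zeros are expected to approximate the frequencies $\lambda_j$ of the Laplacian. We prove this in every dimension, with no pinching or genericity assumption. At high frequency, the zeros near the imaginary axis correspond one to one with the $\lambda_j$, with the optimal error $\mathcal{O}(1/\lambda_j)$.

The zeros lie within $\mathcal{O}(\lambda_j^{-1-\epsilon})$ of the axis, and to that accuracy they are given by the spectrum of an explicit self-adjoint operator.
\end{abstract}

\maketitle

Let $(M,g)$ be a smooth closed connected manifold of dimension $n=d+1\geq 2$ and negative sectional curvature, scaled so that the curvature is at most $-1$. We write $H=-\Delta\geq 0$, with eigenvalues $0=\lambda_0^2<\lambda_1^2\leq\dots$. For an oriented closed geodesic $c$, possibly iterated, let $\ell_c$ be its length, $\ell_c^\sharp$ its primitive length and $P_c$ its linearized Poincar\'e map. The \emph{semiclassical zeta function} is
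\[
Z(s)=\exp\Big(-\sum_c \frac{\ell_c^\sharp}{\ell_c}\,\frac{e^{-s\ell_c}}{|\det(1-P_c)|^{1/2}}\Big).
\]
This Dirichlet series converges to the right of the pressure of $F^{su}/2$, where $F^{su}<0$ is the unstable jacobian, and that pressure is positive. The model case is the following \cite{Sel}.

\begin{theorem*}[Selberg]
On an oriented surface of curvature $-1$, $Z$ is entire, and its non-real zeros are the numbers $\pm i\sqrt{\lambda_j^2-1/4}$ with $\lambda_j>1/2$.
\end{theorem*}

In constant curvature, the eigenfunctions themselves correspond to resonant states of the geodesic flow \cite{DFG,GHW}. Gutzwiller \cite{Gut} and Voros \cite{Vor} proposed that the zeros of $Z$ approximate the quantum spectrum for chaotic systems in general. The error expected in physics is $\mathcal{O}(1/\lambda_j)$ in our units; see \cite{PS} for a discussion. The difficulty is that the zeros lie where the series diverges, so that small corrections to its terms could move them far. Rigorous trace formulae reach lengths of order $\log\lambda$ \cite{JPT}, and so resolve the spectrum only at the scale $1/\log\lambda$.

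The closest earlier result is due to Faure and Tsujii \cite{FT17}, and holds for all contact Anosov flows. They continue $Z$ meromorphically to $\C$. In a half plane containing the imaginary axis, they show that it has finitely many poles and that its zeros satisfy $\Re s\to 0$. They also show that a unit window at height $T$ contains a number of zeros comparable to $T^d$. Related results on the first band of resonances, and on the quantum dynamics it carries, are in \cite{FT15,FG,CG,FT24}. To our knowledge, the individual zeros have not been related to the eigenvalues of $\Delta$ outside locally symmetric spaces. We prove the following.

\begin{theorem}\label{thm:main}
Let $0<\delta<1$. There are $C,\epsilon>0$ such that $Z$ has no pole in $\{\Re s>-\delta,\ \Im s>C\}$, and its zeros there, repeated according to multiplicity, can be labelled $(s_j)_{j\geq j_0}$ so that the following holds.
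\begin{enumerate}[\upshape(I)]
\item $|s_j-i\lambda_j|\leq C/\lambda_j$.
\item $|\Re s_j|\leq C\lambda_j^{-1-\epsilon}$.
\item There is a continuous function $q^u:SM\to\R$, defined in \S\ref{sec:series}, such that the ordered eigenvalues $\mu_j^2$ of the self-adjoint operator $H+\Op(q^u)$ satisfy
\[
|s_j-i\mu_j|\leq C\lambda_j^{-1-\epsilon}.
\]
\end{enumerate}
\end{theorem}

By Selberg's theorem, the order of the error in (I) cannot be improved. On a surface, the mean gap between the $\lambda_j$ is of order $1/\lambda_j$, so (II) and (III) locate each zero to within a vanishing fraction of that gap. With \cite{Ber}, part (I) also gives a Weyl law for the zeros, with remainder $\mathcal{O}(T^d/\log T)$. Quantum ergodicity suggests a refinement, which we do not prove.

\begin{conjecture}
Along a set of indices of density one, $|s_j|^2-\lambda_j^2$ tends to the Liouville average of $q^u$.
\end{conjecture}

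Theorem \ref{thm:main} follows from an exact description of the zeros.

\begin{theorem}\label{thm:model}
There are $\sigma_0,\epsilon>0$ and a holomorphic family of bounded operators $W(\lambda)$ on $L^2(M)$, defined in the half strip $\cD$ of \eqref{eq:D}, such that
\[
\|W(\lambda)-\Op(q^u)\|\leq C|\lambda|^{-\epsilon}.
\]
The function $Z(-i\lambda)$ is holomorphic in $\cD$. Its zeros there are, with multiplicities, those of the Fredholm family $F(\lambda)=H-\lambda^2+W(\lambda)$.
\end{theorem}

Our starting point is the method of Bonthonneau \cite{Bon} for manifolds with cusps. He builds a WKB wave on the universal cover, whose derivatives stay bounded along rays because the flow expands its fronts. He sums it over the group, and then uses stationary phase on a convex hypersurface to obtain one term for each geodesic. This gives a parametrix to the right of the pressure. We use the same three steps to cross that line. We allow the amplitude of the wave to be any function of the jet of its front. Stationary phase, read backwards, then gives a closed system of \emph{exact} equations for the resulting Poincar\'e series. The unitarity of the wave group on $M$ allows us to solve this system.

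Other ideas are borrowed as well. Lifting the flow to a bundle of curvature matrices, to write $Z$ as an alternating product, is due to Cvitanovi\'c and Vattay \cite{CV} and to \cite{FT17}. The smoothing of test functions along stable manifolds is in the spirit of \cite{GL}. Poincar\'e series were treated as correlation functions in \cite{DR}. Our count of zeros adapts the method of Markus and Matsaev \cite{MM}.

The article is organized as follows. Section \ref{sec:fronts} introduces the fronts and their Poincar\'e series. In section \ref{sec:param} we express all these series in terms of a single one. Theorem \ref{thm:model} is proved in section \ref{sec:zeta}, and theorem \ref{thm:main} in section \ref{sec:appl}. The estimates on transport equations are in appendix \ref{app}.

\setcounter{section}{-1}
\section{Preliminaries}

Let $\Mt$ be the universal cover, $r(x,y)$ its distance and $\Gamma=\pi_1(M)$. Fix $\delta\in(0,1)$ and $\vartheta$ with $\max(\delta,1/2)<\vartheta<1$. Fix $A\geq 2$ such that $\vol B(x,T)\leq Ce^{(A-2)T}$ in $\Mt$. The series defining $Z$ converges for $\Re s>A$. We put $s=-i\lambda$ and work in
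\begin{equation}\label{eq:D}
\cD=\{\Re\lambda>\sigma_0,\ -\delta<\Im\lambda<A+1\},
\end{equation}
where $\sigma_0$ will be increased finitely many times. We shall use four known results.

\smallskip
[1] \emph{Positive quantization} \cite[Ch.~VII]{Tay}. There is a continuous linear map $\Op:C^\infty(SM)\to\Psi^0(M)$ such that $\Op(f)\geq0$ when $f\geq 0$. It differs from a standard quantization of symbols of degree $0$ by a continuous map into $\Psi^{-1}(M)$. By positivity, $\|\Op(f)\|\leq C\sup|f|$. So $\Op$ extends to continuous functions, and $\Op(f)$ is self-adjoint for real $f$.

\smallskip
[2] \emph{Oscillatory integrals} \cite{Hor73}. Let $B(x,y)$ be smooth, $\Gamma$-invariant, and supported where $r(x,y)$ lies in a fixed compact subset of $(0,\infty)$. The mixed Hessian of $r$ has rank $d$. Hence the operator on $L^2(M)$ with kernel $\sum_\gamma (e^{i\lambda r}B)(\gamma x,y)$ has norm at most $C|\lambda|^{-d/2}\|B\|_{C^{m_0}}$ for $\lambda\in\cD$, where $m_0$ depends only on $n$.

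\smallskip
[3] \emph{Fredholm families} \cite{GS}. Let $F(\lambda)$ be a holomorphic Fredholm family on a connected open set, invertible at some point. Its \emph{zeros} are the points where it is not invertible. The multiplicity of a zero $\lambda_*$ is the dimension of the space of principal parts at $\lambda_*$ of $F(\lambda)^{-1}h(\lambda)$, for $h$ holomorphic. The argument principle and Rouch\'e's theorem hold with this multiplicity.

\smallskip
[4] \emph{Open hyperbolic systems} \cite[Theorems 1, 2, 4]{DG}. Let $\Phi_t$ be the flow of a non-vanishing vector field on a compact manifold $\overline{\cU}$, pointing strictly inwards at the boundary, with hyperbolic trapped set. Let $\alpha_t$ be a smooth linear lift to a vector bundle, and $\mathcal{T}_t$ the push-forward of densities with values in that bundle. Then
\[
R(s)=\int_0^\infty e^{-st}\mathcal{T}_t\,dt:\ C_c^\infty(\cU)\to\cD'(\cU)
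\]
extends meromorphically to $\C$. Its principal part at $s_*$ is $\sum_{k\geq0}\mathcal{N}^k\Pi\,(s-s_*)^{-k-1}$, where $\Pi$ has finite rank and $\mathcal{N}$ is nilpotent on its range. If $\widehat P_c$ denotes the Poincar\'e map of a closed orbit $c$, then
\begin{equation}\label{eq:DG}
\sum_c \frac{\ell_c^\sharp\, e^{-s\ell_c}\Tr\alpha_c}{|\det(1-\widehat P_c)|}
\end{equation}
extends meromorphically with simple poles, and its residue at $s_*$ is the rank of $\Pi$.

\section{Convex fronts and their Poincar\'e series}\label{sec:fronts}

\subsection{Fronts and their jets}

\begin{definition}
A \emph{front} on an open subset of $\Mt$ is a smooth map $w=(\varphi,\beta,b)$ to $\R\times\R\times\R^{d(d+2)}$ such that, with $N=\nabla\varphi$,
\[
|N|=1,\qquad U:=\nabla^2\varphi|_{N^\perp}>0,\qquad 2N\beta+\Delta\varphi=0,\qquad Nb=0.
\]
The integral curves of $N$ are geodesics, called the \emph{rays} of $w$.
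\end{definition}

Thus $e^{i\lambda\varphi+\beta}$ is a leading order WKB wave. The components of $b$ are needed only in \S\ref{sec:mult}. The outer normal rays of a convex subset of $\Mt$ never meet, so a germ of front extends along its rays for all positive times.

By the \emph{jet of order $j$} of $w$ at $x$, we mean the $(j+2)$-jet of $\varphi$ together with the $j$-jets of $\beta$ and $b$, modulo additive constants. Let $\cJ^j$ be the manifold of these jets. A jet $\xi$ is given by $v=N(x)$ and by the Taylor polynomials of $w\circ\exp_x$ on $v^\perp$. Their remaining coefficients are free, subject to $U>0$. So $\cJ^j/\Gamma$ is an open set with convex fibres in a vector bundle over $SM$, and $\cJ^0=\{(v,U)\}$. Let $\sigma(\xi)$ be the front whose Cauchy data on $\exp_x(v^\perp)$ are exactly these polynomials.

The jet at one point determines the jets further along the ray. This defines a smooth flow $\Phi_t$ on $\cJ^j$, complete for $t\geq0$, with generator $\X$. It covers the geodesic flow $\phi_t$.

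A family $w_\tau$ of fronts on a ball of fixed radius centred at $z$ is \emph{bounded} if $U$ is bounded below by a positive constant and each derivative of positive order in $(\tau,x)$ is bounded. In the next two lemmas, the constants depend only on these bounds. Both are proved in appendix \ref{app}.

\begin{lemma}\label{lem:transport}
Let $w_\tau$ be a bounded family, and $z(t)$ the ray of $w_0$ from $z$. For $k\geq1$ and $\alpha\neq0$, we have at $\tau=0$ and $x=z(t)$, $t\geq 0$,
\[
|\nabla^kw|\leq C,\qquad |\partial_\tau^\alpha w|\leq C,\qquad |\nabla^k\partial^\alpha_\tau w|\leq Ce^{-\vartheta t}.
\]
The jets of $w_0$ at $z(t)$ stay in a compact subset of $\cJ^j/\Gamma$. After a bounded time they lie in a compact set $\cK^j$ that depends only on $M$ and $j$.
\end{lemma}

\begin{lemma}\label{lem:compare}
Let $w,w'$ be bounded fronts with the same value and the same jet of order $j$ at $z$. For $l$ large, both are defined on $B(z(l),3)$, and for every $k$,
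\[
\|w-w'\|_{C^k(B(z(l),1))}\leq C_ke^{-jl/2}.
\]
\end{lemma}

Apply lemma \ref{lem:transport} to the family $\sigma(\xi)$. On compact sets, \emph{all the derivatives of $\Phi_t$ along the fibres over $SM$ are $\mathcal{O}(e^{-\vartheta t})$}. Its other derivatives grow at most exponentially.

\subsection{Amplitudes and Poincar\'e series}\label{sec:series}

An \emph{amplitude of order $j$} is a function $a\in C^\infty(\cJ^j/\Gamma)$. We write $a(w)$ for its value on the jets of $w$. We write $\|a\|_k$ for its $C^k$ norm on a compact set, which may be enlarged finitely many times. The formula
\[
(Qa)(w)=e^{-\beta}\Delta\big(e^\beta a(w)\big)
\]
defines an amplitude of order $j+2$. We let $q=Q1=\Delta\beta+|\nabla\beta|^2$.

Fix a smooth section $o:SM\to\cJ^j/\Gamma$, and put $a_t=a\circ\Phi_t\circ o\circ\phi_{-t}\in C^\infty(SM)$. As the fibres are contracted, $a_t$ converges to a continuous function $a^u$, and
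\begin{equation}\label{eq:au}
\sup|a_t-a^u|\leq Ce^{-\vartheta t}\|a\|_1.
\end{equation}
The function $a^u$ is the value of $a$ on horospherical fronts. This defines $q^u$. It is the analogue of the integrand in the first WKB correction of \cite{Bon}.

We need Fourier expansions of amplitudes. Embed $SM$ in a Euclidean space by a map $\iota$, each component of which is either a function on $M$ or of the form $\br{Y,v}$ for a vector field $Y$. Complete it to an embedding $(\iota,\eta)$ of $\cJ^j/\Gamma$ in $\R^D$, with $\eta$ linear on the fibres. Scale it so that a neighbourhood of $\cK^j$ lands in $(-1,1)^D$. The \emph{modes} of order $j$ are the amplitudes $\e_\zeta=e^{i\zeta\cdot(\iota,\eta)}$, $\zeta\in\Z^D$. After cutting off and extending, any amplitude agrees on $\cK^j$ with a series $\sum\hat a_\zeta\e_\zeta$, where $|\hat a_\zeta|\leq C_k\br{\zeta}^{-k}\|a\|_k$.

A \emph{wave} is a front on the closed exterior of a compact strictly convex hypersurface $\Sigma\subset\Mt$, with $N$ the outer normal along $\Sigma$. The values of $\beta$ and $b$ on $\Sigma$ are arbitrary. For example, the \emph{spherical wave} $w_y$ has $\varphi=r(\cdot,y)$, $b=0$, and $e^{-2\beta}$ equal to the volume density in polar coordinates at $y$.

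Only finitely many orders $j$ will occur. Choose $t_w$ so that, for these orders, $w$ is defined and has its jets in $\cK^j$ on $\{\varphi\geq t_w-3\}$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,t_w]$ and to $1$ on $[t_w+1,\infty)$. Set
\[
E[a](x)=E_w[a](x,\lambda)=\sum_{\gamma\in\Gamma}\big(\chi(\varphi)\,e^{i\lambda\varphi+\beta}\,a(w)\big)(\gamma x).
\]
Since $\beta$ decreases along rays, this converges in $C^\infty(M)$ for $\Im\lambda>A$. All identities between such series are first understood in that region. Replacing $\chi$ by $\chi'$ or $\chi''$ gives finite sums $E'[a]$ and $E''[a]$, which are entire in $\lambda$. The eikonal and transport equations give
\begin{equation}\label{eq:wkb}
(\lambda^2-H)E[a]=E[2i\lambda\X a+Qa]+2E'[i\lambda a+\X a]+E''[a].
\end{equation}
The number $t_w$, and all constants written $C_w$, are uniform over compact smooth families of waves.

\section{Parametrix for the Poincar\'e series}\label{sec:param}

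We aim to express every $E[a]$ in terms of $E[1]$. We first do so up to errors that gain a factor $1/\lambda$, but involve rougher amplitudes of higher order. We then show that such amplitudes can be traded for smooth ones of a fixed order, at the cost of a fixed power of $\lambda$.

\subsection{Identities up to order $1/\lambda$}

Fix an order $j$. A \emph{remainder} is an expression
\[
\sum_\zeta\Big(\lambda^{-1}T_\zeta E[\e_\zeta]+T'_\zeta E'[\e_\zeta]+T''_\zeta E''[\e_\zeta]\Big).
\]
Here the modes have order $j+2$, and the coefficients are bounded operators on $L^2(M)$, holomorphic in $\lambda\in\cD$ and independent of $w$. Its \emph{$k$-size} is
\[
\sum_\zeta\br{\zeta}^k\sup_{\cD}\big(\|T_\zeta\|+\|T'_\zeta\|+\|T''_\zeta\|\big).
\]
We write $\equiv$ for equality up to a remainder.

Let $a$ have order $j$, and let $t\geq0$. The amplitude $(a-a_t)\circ\Phi_t$ vanishes on the section $o$. Expanding it in the variable $\eta$ alone, we can write it on $\cK^j$ as $\sum_\nu f_\nu\e_\nu$, with $f_\nu\in C^\infty(SM)$. The contraction of the fibres gives
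\begin{equation}\label{eq:fnu}
\sum_\nu\br{\nu}^k\sup|f_\nu|\leq
\begin{cases}
C_ke^{-\vartheta t}\|a\|_{k+D+1}&\text{for every }a,\\
C_ke^{-\vartheta t}\br{\zeta}&\text{if }a=\e_\zeta\text{ and }\br\zeta\leq e^{\vartheta t}.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:step}
We have
\begin{equation}\label{eq:step}
E[a]\equiv\Op(a_t)E[1]+e^{it(\lambda-\sqrt H)}\sum_\nu\Op(f_\nu)E[\e_\nu].
\end{equation}
For each $k$ there are $C_1\geq1$ and $m$ such that the remainder has $k$-size at most $Ce^{C_1t}\|a\|_m$.
\end{lemma}

\begin{proof}
In each step below, the $k$-size is bounded by a $C^m$ norm of the amplitudes and symbols involved. The operator $\Theta=\lambda(\lambda+\sqrt H)^{-1}$ is uniformly bounded on $\cD$. By \eqref{eq:wkb}, $(\lambda-\sqrt H)E[a]\equiv2i\Theta E[\X a]$. Now $2\Theta-1=\lambda^{-1}\Theta(\lambda-\sqrt H)$, and $\X a$ still has order $j$. Using the same identity for $\X a$, we get
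\begin{equation}\label{eq:half}
(\lambda-\sqrt H)E[a]\equiv iE[\X a].
\end{equation}
So the $t$-derivative of $e^{it(\lambda-\sqrt H)}E[a\circ\Phi_t]$ is a remainder, and
\begin{equation}\label{eq:prop}
E[a]\equiv e^{it(\lambda-\sqrt H)}E[a\circ\Phi_t].
\end{equation}

Let $\Lambda=(1+H)^{1/2}$. From \eqref{eq:half} and
\[
\Lambda^{-1}=\lambda^{-1}\Lambda^{-1}\sqrt H+\lambda^{-1}\Lambda^{-1}(\lambda-\sqrt H),
\]
we see that $\Lambda^{-1}E[a]\equiv0$. Hence $BE[a]\equiv0$ for every $B\in\Psi^{-1}(M)$. Let $Y$ be a vector field, $D_Y=-iY$ and $p=\br{Y,v}$. Differentiating the series gives $\lambda^{-1}D_YE[a]\equiv E[pa]$. Moreover
\[
D_Y\Lambda^{-1}-\lambda^{-1}D_Y=\lambda^{-1}D_Y\Lambda^{-1}(\lambda-\Lambda),
\]
where $D_Y\Lambda^{-1}$ and $\Lambda-\sqrt H$ are bounded. So $D_Y\Lambda^{-1}E[a]\equiv E[pa]$. By the symbolic calculus,
\[
\Op(fp)E[a]\equiv\Op(f)E[pa]\qquad\text{for }f\in C^\infty(SM).
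\]
This also holds when $p$ is a function on $M$, hence for every component of $\iota$. Therefore the $u$-derivative of $\Op(e^{i(1-u)\theta\cdot\iota})E[e^{iu\theta\cdot\iota}a]$ is a remainder, of size polynomial in $\theta$. Integrate over $u\in[0,1]$, and sum the Fourier series $f=\sum\hat f_\theta e^{i\theta\cdot\iota}$. This gives
\begin{equation}\label{eq:mult}
E[fa]\equiv\Op(f)E[a],
\end{equation}
with $k$-size at most $C\|f\|_{C^m}\|a\|_m$.

Finally, apply \eqref{eq:prop} to $a-a_t$, and then \eqref{eq:mult} to $a_t\cdot 1$ and to each $f_\nu\e_\nu$. The norms that appear, including $\sum_\nu\br\nu^m\|f_\nu\|_{C^m}$, are at most $Ce^{C_1t}$ times a fixed norm of $a$.
\end{proof}

\subsection{An exact Huygens principle}

\begin{proposition}\label{prop:huygens}
Let $J>4A$ be an integer, and let $\sigma_0$ be large. Every amplitude $a$, of any given order, satisfies
\[
E_w[a]=\sum_\zeta T_\zeta(\lambda)E_w[\e_\zeta]+h_w(\lambda),
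\]
where the modes have order $J+2n$. The operators $T_\zeta$ do not depend on $w$. Both $T_\zeta$ and $h_w$ are holomorphic in $\cD$, and for every $k$,
\[
\|T_\zeta\|\leq C_k\br\zeta^{-k}|\lambda|^{3n}\|a\|_{2J},\qquad \|h_w\|_{L^2}\leq C_w|\lambda|^{3n}\|a\|_{2J}.
\]
\end{proposition}

\begin{proof}
We prove the identity at each $x\in\Mt$. The constants do not depend on $x$, and all choices can be made measurably in $x$. Jets are of order $J$, and $\psi\in C_c^\infty(\cJ^J/\Gamma)$ equals $1$ on $\cK^J$. Estimates on jets are meant on compact subsets of $\cJ^J/\Gamma$.

For an integer $T\geq1$, let $S_T$ be the sphere of radius $T$ about $x$. Let $\cS_T$ be the manifold of jets whose vector $v$ is an inner normal of $S_T$. By lemma \ref{lem:transport}, these manifolds have uniformly bounded geometry. If a ray of a front reaches $x$, let $z_T$ be the point where it enters $S_T$, and $\xi_T\in\cS_T$ the jet there. We put $z_0=x$. The point $z_T$ is a critical point of $\varphi|_{S_T}$, with $\varphi(z_T)=\varphi(x)-T$. The Hessian there is
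\[
\mathsf{h}=U+\nabla^2r(\cdot,x)|_{N^\perp}\geq1.
\]
Lemma \ref{lem:transport} for the family $\sigma(\xi)$, with the implicit function theorem for $z_T$, gives two facts.
\begin{enumerate}[(a)]
\item The derivatives of positive order of $\Phi_l:\cS_{T+l}\to\cS_T$ are $\mathcal{O}(e^{-\vartheta l})$.
\item The number $\beta(x)-\beta(z_T)\leq0$ is a function of $\xi_T$. Its derivatives of positive order are bounded uniformly in $T$.
\end{enumerate}

For a function $G$ of the front, put
\[
[G]_T=\sum\chi(\varphi(x)-T)\,e^{i\lambda\varphi(x)+\beta(x)}\,G,
\]
where the sum runs over the translates $w\circ\gamma$. A function on $\cS_T$ is viewed as a function of the front through $\xi_T$. We have $E[a](x)=[a]_0$. The difference $[G]_T-[G]_{T+l}$ is a finite sum, and on $\cD$,
\begin{equation}\label{eq:bdry}
\big|[G]_T-[G]_{T+l}\big|\leq C_we^{A(T+l)}\sup|G|.
\end{equation}
We call such finite sums \emph{boundary terms}. They will make up $h_w$.

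\smallskip
\textbf{1. Truncating the jets.} Let $T\geq 0$. Consider the fronts that have a ray through $x$ and whose jets on $B(z_T,3)$ lie in $\cK^J$. Let $G$ be a function of their restriction to $B(z_T,1)$, modulo constants. We call $G$ \emph{regular} if it has two properties on bounded families. First, its derivatives in $\tau$ of order at most $2J$ are bounded. Second, among fronts that share the ray through $x$, it is Lipschitz for some $C^k$ norm. An example, with $T=0$ and bounds $\mathcal{O}(\|a\|_{2J})$, is $G=a(w)(x)$.

Let $G$ be regular. For $l\geq l_0$, with $l_0$ large and fixed, put $G_l=G(\sigma(\xi_{T+l}))$. By lemma \ref{lem:transport}, this is a function on $\cS_{T+l}$ that is bounded in $C^{2J}$. Lemma \ref{lem:compare} gives $|G-G_l|\leq C_we^{-Jl/2}$ on the translates counted in $[\,\cdot\,]_{T+l}$. Applied to the front $\sigma(\xi_{T+l})$, it also gives $|G_l-G_{l-1}|\leq Ce^{-Jl/2}$ on $\cS_{T+l}$. By interpolation,
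\[
\|\psi(G_l-G_{l-1})\|_{C^J(\cS_{T+l})}\leq Ce^{-Jl/4}.
\]
With $G_{l_0-1}=0$, a telescoping sum yields
\begin{equation}\label{eq:tele}
\begin{split}
[G]_T={}&\sum_{l\geq l_0}[\psi(G_l-G_{l-1})]_{T+l}+\big([G]_T-[G]_{T+l_0}\big)\\
&+\sum_{l\geq l_0}\big([G-G_l]_{T+l}-[G-G_l]_{T+l+1}\big).
\end{split}
\end{equation}
By \eqref{eq:bdry}, the boundary terms converge on $\cD$, and their sum is $\mathcal{O}(C_we^{AT})$.

\smallskip
\textbf{2. Smoothing.} Let $f\in C^J(\cS_T)$ be supported in $\operatorname{supp}\psi$. Use mollifiers with vanishing moments, in uniform charts, at the scales $e^{-l/2}$. This gives $f=\sum_{l\geq0}f^{(l)}$, with
\[
\|f^{(l)}\|_{C^k}\leq C_ke^{(k-J)l/2}\|f\|_{C^J}\qquad\text{for all }k\geq0.
\]
Since $\vartheta>1/2$, fact (a) shows that for \emph{every} $k$,
\[
\|\psi\cdot(f^{(l)}\circ\Phi_l)\|_{C^k(\cS_{T+l})}\leq C_ke^{-Jl/2}\|f\|_{C^J}.
\]
Moreover $[f]_T=\sum_l[\psi\cdot(f^{(l)}\circ\Phi_l)]_{T+l}$, up to boundary terms of total size at most $C_we^{AT}\|f\|_{C^J}$.

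\smallskip
\textbf{3. Stationary phase.} Now let $f\in C^\infty(\cS_T)$ be supported in $\operatorname{supp}\psi$. On $\cS_T$, put
\[
\tilde f=(2\pi i)^{-d/2}(\det\mathsf{h})^{1/2}e^{\beta(x)-\beta(z_T)}f.
\]
Extend $\tilde f$ to all jets based on $S_T$, by a retraction onto $\cS_T$ and a cutoff in $v$ near the inner normal. Take the cutoff narrow enough. Then, for a front with jets in $\cK^J$ near $z\in S_T$, the condition $\tilde f(w)(z)\neq0$ forces a critical point of $\varphi|_{S_T}$ close to $z$, at which $N$ is the inner normal. This point is $z_T$, as only one ray passes through $x$. So $\tilde f(w)$ is supported in a small neighbourhood of $z_T$, on which $\varphi|_{S_T}$ is strictly convex. Define $G_\lambda$ by
\[
f(\xi_T)=\lambda^{d/2}\int_{S_T}e^{i\lambda(\varphi(z)-\varphi(z_T))+\beta(z)-\beta(x)}\tilde f(w)(z)\,dz+\lambda^{-1}G_\lambda(w).
\]
Apply stationary phase with parameters \cite[\S7.7]{Hor}, placing the factor that involves $\Im\lambda$ in the amplitude. The leading term of the integral is $f(\xi_T)$. Together with (b), this shows that $G_\lambda$ is regular, uniformly in $T$ and $\lambda\in\cD$, with bounds controlled by a fixed $C^k$ norm of $f$. For the Lipschitz bound, interpolate linearly between the two phases and between the two amplitudes. Clearly $G_\lambda$ is holomorphic in $\lambda$.

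For $z\in S_T$, let $\tilde f_z$ be an amplitude that agrees with $\tilde f$ over $z$, with $\|\tilde f_z\|_k\leq C_k\|f\|_{C^k}$. Summing over the translates, we obtain
\begin{equation}\label{eq:kirch}
[f]_T=\lambda^{d/2}e^{i\lambda T}\int_{S_T}E[\tilde f_z](z)\,dz+\lambda^{-1}[G_\lambda]_T+\text{a boundary term}.
\end{equation}
The last term comes from replacing $\chi(\varphi(z_T))$ by $\chi(\varphi(z))$. It only involves translates with $\varphi(x)\leq T+t_w+2$, so it is at most $C_w|\lambda|^{d/2}e^{AT}\sup|f|$.

\smallskip
\textbf{4. Iteration.} Let $\mathcal{A}$ be the Banach space of sequences $\mathbf{f}=(f_T)_{T\geq1}$, with $f_T\in C^J(\cS_T)$ supported in $\operatorname{supp}\psi$, and with norm $\sum e^{AT}\|f_T\|_{C^J}$. For $\Im\lambda>A$, $[\mathbf{f}]=\sum[f_T]_T$ is a continuous linear form on $\mathcal{A}$. Apply step 2 to each $f_T$, step 3 to each resulting smooth function, and step 1 to each $G_\lambda$. Since $J>4A$, all the sums converge, and
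\[
[\mathbf{f}]=\mathcal{I}(\mathbf{f})+[\mathcal{R}_\lambda\mathbf{f}]+\mathcal{B}(\mathbf{f}).
\]
Here $\mathcal{I}$ collects the integrals in \eqref{eq:kirch}. The form $\mathcal{B}$ collects the boundary terms; it is holomorphic in $\cD$, of norm at most $C_w|\lambda|^{d/2}$. The operator $\mathcal{R}_\lambda$ on $\mathcal{A}$ is holomorphic, independent of $w$, and of norm at most $C/|\lambda|$. So for $\sigma_0$ large,
\[
[\mathbf{f}]=(\mathcal{I}+\mathcal{B})\big((1-\mathcal{R}_\lambda)^{-1}\mathbf{f}\big).
\]
By \eqref{eq:tele} with $T=0$, $E[a](x)$ equals $[\mathbf{f}]$ up to boundary terms, for some $\mathbf{f}$ with $\|\mathbf{f}\|\leq C\|a\|_{2J}$.

It remains to rewrite the point values $E[\tilde f_z](z)$ in $\mathcal{I}$. The operator $(1+H)^{-n}$ maps $L^2(M)$ to $C^0(M)$. Differentiating the series, $(1+H)^nE[\tilde f_z]$ is a polynomial in $\lambda$ of degree $2n$. Up to finite sums, its coefficients are series with amplitudes of order $J+2n$. Expand these in modes. By step 2, all their $C^k$ norms are controlled by the norm of $\mathcal{A}$. Since $|e^{i\lambda T}|\vol(S_T)\leq Ce^{AT}$, the stated bounds follow.
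\end{proof}

\subsection{Main result}

Suppose that a function $h_w(\lambda)\in L^2(M)$ is attached to each wave. We denote by $h^\flat(\lambda)$ the operator $f\mapsto\int_Mh_{w_y}(\lambda)f(y)\,dy$ on $L^2(M)$, where $y$ is lifted to a fundamental domain.

\begin{theorem}[Parametrix for the Poincar\'e series]\label{thm:param}
There are $\sigma_0,\epsilon>0$ and $k$ such that, for every amplitude $a$ of order $2$ and every wave $w$,
\[
E_w[a]=\mathcal{Q}_a(\lambda)E_w[1]+h_{w,a}(\lambda).
\]
The operator $\mathcal{Q}_a$ does not depend on $w$. Both $\mathcal{Q}_a$ and $h_{w,a}$ are linear in $a$ and holomorphic in $\cD$. If $\|a\|_k\leq1$, then
\[
\|\mathcal{Q}_a-\Op(a^u)\|\leq C|\lambda|^{-\epsilon},\qquad\|h_{w,a}\|\leq C_w|\lambda|^{1/2},\qquad\|h_a^\flat\|\leq C|\lambda|^{(1-d)/2}.
\]
\end{theorem}

\begin{proof}
Let $I=5n$ and $j_i=J+2n+2i$ for $0\leq i\leq I$. Let $\mathbf{E}_i$ be the sequence of the $E[\e_\zeta]$, for the modes of order $j_i$. We measure it in the norm $\sup_\zeta\br\zeta^{-k_i}\|\cdot\|_{L^2}$. The exponents $k_i$ are chosen by descending induction, starting from $k_I=\max(2J,m_0)$.

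Given $k_{i+1}$, apply lemma \ref{lem:step} with $k=k_{i+1}$ to each mode $\e_\zeta$ of order $j_i$, with the time
\[
t=t_0+\vartheta^{-1}\log\br\zeta.
\]
The remainder has $k_{i+1}$-size at most $C(t_0)\br\zeta^{k_i}$, for some $k_i\geq k_{i+1}$ that does not depend on $t_0$. This fixes $k_i$. The wave group is unitary, so $\|e^{it(\lambda-\sqrt H)}\|\leq e^{\delta t}$ on $\cD$. By [1] and \eqref{eq:fnu}, the last term of \eqref{eq:step} is then an operator of norm at most $Ce^{-(\vartheta-\delta)t_0}$ applied to $\mathbf{E}_i$. Choose $t_0$ to make this norm at most $1/2$. A Neumann series gives
\[
\mathbf{E}_i=\mathbf{Q}_iE[1]+\lambda^{-1}\mathbf{T}_i\mathbf{E}_{i+1}+\mathbf{h}_i\qquad(0\leq i<I).
\]
The operators $\mathbf{Q}_i$ and $\mathbf{T}_i$ are holomorphic and bounded on $\cD$, and independent of $w$. The term $\mathbf{h}_i$ is built from the sums $E'$ and $E''$. So $\|\mathbf{h}_i\|\leq C_w$, and $\|\mathbf{h}_i^\flat\|\leq C|\lambda|^{-d/2}$ by [2].

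Proposition \ref{prop:huygens} closes the system. It gives $\mathbf{E}_I=\mathbf{T}_I\mathbf{E}_0+\mathbf{h}_I$, where $\mathbf{T}_I$ and $\mathbf{h}_I$ are $\mathcal{O}(|\lambda|^{3n})$. After substitution, both are multiplied by $\lambda^{-5n}$, and we can solve for $\mathbf{E}_0$. Expanding in modes, every amplitude $a$ of order at most $j_0$, and in particular of order $4$, satisfies
\begin{equation}\label{eq:first}
E[a]=\mathcal{Q}'_aE[1]+h'_a.
\end{equation}
Up to a fixed norm of $a$, we have $\|\mathcal{Q}'_a\|\leq C$, $\|h'_a\|\leq C_w$ and $\|(h'_a)^\flat\|\leq C|\lambda|^{-d/2}$.

Now let $a$ have order $2$, and insert \eqref{eq:first} in the last term and in the remainder of \eqref{eq:step}. By \eqref{eq:au} and \eqref{eq:fnu}, we get for each integer $t\geq0$ an identity $E[a]=\mathcal{Q}_a^tE[1]+h_a^t$, with
\[
\|\mathcal{Q}_a^t-\Op(a^u)\|\leq C\big(e^{-(\vartheta-\delta)t}+e^{C_1t}/|\lambda|\big).
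\]
The term $h^t_a$ obeys the bounds of $h'_a$, multiplied by $e^{C_1t}$. To keep holomorphy, we average over $t$ instead of choosing $t$ as a function of $\lambda$. Let
\[
g_{-1}=0,\qquad g_t=(1+\lambda e^{-2C_1t})^{-1},\qquad \omega_t=g_t-g_{t-1}.
\]
Then $\sum\omega_t=1$ and $|\omega_t|\leq C\min(x_t,1/x_t)$, where $x_t=|\lambda|e^{-2C_1t}$. With $\epsilon=(\vartheta-\delta)/(2C_1)<1/2$, it follows that
\[
\sum|\omega_t|e^{C_1t}\leq C|\lambda|^{1/2},\qquad\sum|\omega_t|e^{-(\vartheta-\delta)t}\leq C|\lambda|^{-\epsilon}.
\]
We take $\mathcal{Q}_a=\sum\omega_t\mathcal{Q}_a^t$ and $h_{w,a}=\sum\omega_th_a^t$.
\end{proof}

\section{From the Poincar\'e series to the zeta function}\label{sec:zeta}

Let $W=\mathcal{Q}_q$ and $F(\lambda)=H-\lambda^2+W(\lambda)$. This is a holomorphic Fredholm family from the domain of $H$ to $L^2(M)$. It is invertible when $|\Im\lambda^2|>\|W\|$. By \eqref{eq:wkb} with $a=1$ and theorem \ref{thm:param},
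\begin{equation}\label{eq:cont}
E_w[1]=-F^{-1}\big(h_{w,q}+2i\lambda E'[1]+E''[1]\big).
\end{equation}
Hence $E_w[1]$ extends meromorphically to $\cD$, and so does $E_w[a]$ for $a$ of order $2$. Away from the zeros of $F$, these extensions are locally bounded, uniformly over compact families of waves. By Vitali's theorem, their Laurent coefficients are continuous in the parameters of such a family, and can be integrated in these parameters. It remains to compare multiplicities.

\subsection{Spherical waves}

\begin{lemma}\label{lem:green}
For $\sigma_0$ large, we have on $\cD$
\[
F^{-1}=\big(G_0+\kappa\lambda^{d/2-1}E[1]^\flat\big)B,
\]
where $\kappa\neq0$ is a constant, and $G_0$ and $B$ are holomorphic families of bounded operators.
\end{lemma}

\begin{proof}
Let $\mathcal{G}(r)$ be the outgoing fundamental solution of $-\Delta-\lambda^2$ on $\R^n$. For $|\lambda|r\geq1$ it equals
\[
\kappa\lambda^{d/2-1}r^{-d/2}e^{i\lambda r}\big(1+\mathcal{O}(1/|\lambda r|)\big),
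\]
with symbol estimates in $\lambda r$. For the wave $w_y$, the function $u_0=r^{d/2}e^\beta$ is the first Hadamard coefficient. It is smooth on $\Mt\times\Mt$, and $(H-\lambda^2)(u_0\mathcal{G})=\delta_y-\mathcal{G}\Delta u_0$ by \cite[\S17.4]{Hor}. Let $G_0$ be the operator on $M$ obtained by summing $(1-\chi(r))u_0\mathcal{G}$ over $\Gamma$. Put $G=G_0+\kappa\lambda^{d/2-1}E[1]^\flat$. The leading terms of the commutators with $\chi$ cancel, so
\[
(H-\lambda^2)G=1+G_1-\kappa\lambda^{d/2-1}E[q]^\flat.
\]
Like $G_0$, the operator $G_1$ comes from a kernel with $r$ bounded on its support, and with the size and oscillation of $\mathcal{G}$.

Both $G_0$ and $G_1$ have norm $\mathcal{O}(1/|\lambda|)$. Indeed, the region $r\leq1/|\lambda|$ contributes $\mathcal{O}(|\lambda|^{-2})$ by Schur's test. After rescaling, the estimate in [2] shows that each region $r\sim2^{-p}\geq1/|\lambda|$ contributes $\mathcal{O}(2^{-p}/|\lambda|)$. By theorem \ref{thm:param},
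\[
FG=1+G_1+WG_0-\kappa\lambda^{d/2-1}h_q^\flat=1+\mathcal{O}(|\lambda|^{-1/2}).
\]
The right-hand side is holomorphic in $\cD$, and we let $B$ be its inverse.
\end{proof}

\subsection{Reformulating the zeta function}

We follow the construction of \cite{CV,FT17}. On $\cJ^0$ the flow is given by the Riccati equation $U'=-U^2-R_v$, where $-k_{max}^2\leq R_v\leq-1$. Therefore
\[
\X\Tr(U+U^{-1})\leq d(1+k_{max}^2)-\Tr(U^2+U^{-2}).
\]
For $C$ large, $\cU=\{\Tr(U+U^{-1})<C\}\subset\cJ^0/\Gamma$ contains $\cK^0$, and $\X$ points strictly inwards on $\partial\cU$. The flow contracts the fibres and covers an Anosov flow. So its trapped set is a graph over $SM$, and is hyperbolic. Its closed orbits correspond to the closed geodesics, with the same primitive periods.

Let $\mathbb{J}_t(v,U)$ be the Jacobi matrix with initial data $(1,U)$. On the bundle $\mathcal{F}=v^\perp$, consider the cocycle $L_t=(\mathbb{J}_t^{-1})^T$. It describes the evolution of $db$ along a ray. Tangent vectors to the fibres of $\cJ^0$ evolve by its symmetric square $S^2L_t$. Over a closed geodesic, the eigenvalues of $L_c$ have modulus less than $1$, and
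\begin{align*}
|\det(1-P_c)|&=|\det\mathbb{J}_c|\det(1-L_c)^2,\\
|\det(1-\widehat P_c)|&=|\det(1-P_c)|\det(1-S^2L_c).
\end{align*}
Let $\mathcal{E}_p=\bigwedge^p(\mathcal{F}\oplus S^2\mathcal{F})$. Give it the lift $\alpha^p_t$ induced by $L_t$, multiplied by $|\det\mathbb{J}_t|^{1/2}$. Then
\[
\sum_p(-1)^p\frac{\Tr\alpha_c^p}{|\det(1-\widehat P_c)|}=\frac{|\det\mathbb{J}_c|^{1/2}\det(1-L_c)}{|\det(1-P_c)|}=\frac{1}{|\det(1-P_c)|^{1/2}}.
\]
So $Z'/Z$ is the alternating sum of the series \eqref{eq:DG} for the bundles $\mathcal{E}_p$. Let $R_p$ be the corresponding resolvents, and $\Pi_p$ their residues at a point $s_*$. By [4], $Z$ is meromorphic on $\C$, and
\begin{equation}\label{eq:order}
\operatorname{ord}_{s_*}Z=\sum_p(-1)^p\operatorname{rank}\Pi_p.
\end{equation}

\subsection{Multiplicities}\label{sec:mult}

For a wave $w$, define a distribution $u_w(\lambda)$ on $\cU$, supported in $\cK^0$, by
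\[
\br{u_w,a}=\int_ME_w[a]\,dx.
\]
For $\Im\lambda>A$, it is the image of the measure $\chi(\varphi)e^{i\lambda\varphi+\beta}dx$ under the jet map. Normalize $\varphi=0$ on $\Sigma$, and let $\varpi_w$ be the image in $\cJ^0/\Gamma$ of the measure $e^\beta d\vol_\Sigma$. Along rays, the area is multiplied by $|\det\mathbb{J}_t|$ and $e^\beta$ by $|\det\mathbb{J}_t|^{-1/2}$. Hence, for $p=0$,
\begin{equation}\label{eq:corr}
\int_0^\infty e^{i\lambda t}\mathcal{T}_t\varpi_w\,dt=u_w(\lambda)+\text{an entire function}.
\end{equation}
The same holds for the bundle $\mathcal{F}^{\otimes m}$, $m\leq d(d+2)$, once both measures are multiplied by $db_1\otimes\dots\otimes db_m$.

\begin{lemma}\label{lem:superpose}
\textup{(1)} Every smooth compactly supported density on $\cU$ is a finite linear combination of integrals $\int\varpi_{w_\tau}d\tau$ over compact smooth families of waves. The same holds for densities with values in $\mathcal{F}^{\otimes m}$, using the factors $db_1\otimes\dots\otimes db_m$.

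\textup{(2)} Every wave $w$ lies in a smooth family $w_\tau$, with $w_0=w$, such that $\int\rho(\tau)\varpi_{w_\tau}d\tau$ is a smooth density for every smooth $\rho$ supported near $0$.
\end{lemma}

\begin{proof}
Choose finitely many functions $f_i$ on $\Sigma$ that span the $2$-jets at each point. Let $\Sigma_\tau$ be the normal graph of $\sum\tau_if_i$. The map that sends $(\tau,z)$ to the jet $(v,U)$ of $\Sigma_\tau$ above $z\in\Sigma$ is a submersion near $\tau=0$. This gives (2).

Every $(v,U)$ is the jet of some compact strictly convex hypersurface. Indeed, in normal coordinates with $v=\partial_{x_n}$, take $\{x_n+\frac12\br{Ux',x'}+Kx_n^2=0\}$. For $K$ large, the solid ellipsoid is small, and the defining function has bounded differential and positive definite Riemannian Hessian on it. By a partition of unity, a smooth density on $\cU$ is therefore a finite sum of images of smooth densities in $(\tau,z)$. On $\Sigma_\tau$, a smooth density is a linear combination of positive ones. A tensor is a finite sum of products $db_1\otimes\dots\otimes db_m$ with smooth coefficients. This gives (1).
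\end{proof}

\begin{proof}[Proof of theorem \ref{thm:model}]
The bound on $W$ is in theorem \ref{thm:param}. Fix $\lambda_*\in\cD$ and $s_*=-i\lambda_*$.

First let $p\geq1$. Then $\mathcal{E}_p$ is an invariant subbundle of a sum of bundles $\mathcal{F}^{\otimes m}$, with $1\leq m\leq d(d+2)$. By \eqref{eq:corr} and lemma \ref{lem:superpose}(1), the matrix elements of $R_p$ are, up to entire functions, superpositions of integrals $\int_ME_w[a]$. The amplitudes have the form
\[
a=\br{f(v,U),db_1\otimes\dots\otimes db_m}.
\]
Let $w'$ be the wave obtained from $w$ by changing the sign of $b_1$, with the same cutoff. Then $E_{w'}[a]=-E_w[a]$ and $E_{w'}[1]=E_w[1]$. Theorem \ref{thm:param} gives $2E_w[a]=h_{w,a}-h_{w',a}$, which is holomorphic in $\cD$. So $\Pi_p=0$.

Now let $p=0$. Let $\cV_R$, $\cV_u$, $\cV_E$ and $\cV_F$ be the spans of the principal parts at $\lambda_*$ of
\[
\pi(\lambda)R_0(-i\lambda)f,\qquad\pi(\lambda)u_w(\lambda),\qquad\pi(\lambda)E_w[1],\qquad F(\lambda)^{-1}h(\lambda),
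\]
respectively. Here $\pi$ ranges over polynomials, $f$ over smooth compactly supported densities, $w$ over waves, and $h$ over holomorphic germs with values in $L^2(M)$.

By [4], an element of $\cV_R$ is determined by its residue, so $\dim\cV_R=\operatorname{rank}\Pi_0$. By [3], $\dim\cV_F$ is the multiplicity of $\lambda_*$ as a zero of $F$. Equation \eqref{eq:cont} gives $\cV_E\subset\cV_F$. By lemma \ref{lem:green}, each element of $\cV_F$ is an integral over $y$ of elements of $\cV_E$. So $\cV_E=\cV_F$.

The push-forward to $M$ sends $u_w$ to $E_w[1]$, so it maps $\cV_u$ onto $\cV_E$. This map is injective: if $\sum\pi_iE_{w_i}[1]$ is holomorphic at $\lambda_*$, then so is $\sum\pi_iE_{w_i}[a]$ for every $a$, by theorem \ref{thm:param}.

Finally, \eqref{eq:corr} and lemma \ref{lem:superpose}(1) give $\cV_R\subset\cV_u$. Conversely, given $w$, replace $\Sigma$ by a distant level set of $\varphi$, so that $\varpi_w$ is supported in $\cU$. By lemma \ref{lem:superpose}(2), the principal part of $\pi\int\rho(\tau)u_{w_\tau}d\tau$ lies in $\cV_R$. Letting $\rho$ tend to a Dirac mass shows that $\cV_u\subset\cV_R$.

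The four spaces thus have the same dimension, and \eqref{eq:order} concludes the proof.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Complex analysis and Fredholm families}

The perturbation in theorem \ref{thm:model} is not self-adjoint, and may be much larger than the gaps between eigenvalues. So Rouch\'e's theorem alone does not pair zeros with eigenvalues.

\begin{lemma}\label{lem:count}
Let $H_0$ be self-adjoint and bounded below, with compact resolvent. Let $e_0\leq e_1\leq\dots$ be its eigenvalues, and assume that their counting function satisfies $\mathsf{N}(t)=\mathcal{O}(t^n)$. Let $\Omega(z)$ be holomorphic for $|\Im z|<2$ and $\Re z$ large, with $\|\Omega(z)\|=\mathcal{O}(|z|^{-\alpha})$ for some $\alpha>0$. Then the zeros of $F(z)=H_0-z+\Omega(z)$ with large real part can be labelled $(z_j)_{j\geq j_0}$ so that
\[
z_j=e_j+\mathcal{O}(e_j^{-\alpha}\log e_j).
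\]
\end{lemma}

\begin{proof}
Choose $\rho=\rho(t)=Ct^{-\alpha}$ so that $\|\Omega(z)\|\leq\rho(t)$ for $\Re z\geq t-1$. The zeros satisfy $|\Im z|\leq\rho(\Re z)$, so we only need to count them by real part. Below, $t$ is large and is not the real part of a zero.

\textbf{1.} Let $m(t)$ be the number of eigenvalues in $(t-4\rho,t+4\rho)$. Move those that are at most $t$ to $t-4\rho$, and the others to $t+4\rho$. This replaces $H_0$ by $H_0-K_t$, where $K_t$ has rank at most $m(t)$ and norm at most $4\rho$. For $|\Re z-t|\leq2\rho$, the operator $F_t=F-K_t$ is invertible, with $\|F_t^{-1}\|\leq1/\rho$. In that strip,
\[
D_t=\det(FF_t^{-1})=\det(1+K_tF_t^{-1})
\]
is holomorphic and bounded by $5^{m(t)}$. Where moreover $|\Im z|\geq100\rho$, we have $\|K_tF_t^{-1}\|\leq1/10$. There $D_t$ has the principal logarithm $\Tr\log(1+K_tF_t^{-1})$, of modulus at most $m(t)$.

Continue this logarithm upwards along $\Re z=t$, from $t-i$ to $t+i$. It ends at the principal value plus $2\pi i\nu(t)$, for an integer $\nu(t)$. Apply Jensen's inequality at the scale $\rho$, with base point $t+100i\rho$, to bound the variation of $\arg D_t$ in the usual way. This gives $|\nu(t)|\leq Cm(t)$.

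\textbf{2.} Fix $t_1$ large, and let $t>t_1+2$. Put $G=F-K_{t_1}-K_t$. On the boundary of the rectangle $[t_1,t]+i[-1,1]$, we have $\|\Omega(G-\Omega)^{-1}\|\leq1/4$. By Rouch\'e's theorem, $G$ has $\mathsf{N}(t)-\mathsf{N}(t_1)$ zeros inside. The number of zeros of $F$ exceeds this by the winding number of $\det(FG^{-1})$.

On the horizontal sides, $FG^{-1}$ is close to the identity. On the right side, write $FG^{-1}=(FF_t^{-1})(1+K_{t_1}G^{-1})$. The second factor is close to the identity, because
\[
\|K_{t_1}G^{-1}\|\leq2\|K_{t_1}(G-\Omega)^{-1}\|\leq8\rho(t_1).
\]
The left side is treated in the same way. So the winding number is $\nu(t)-\nu(t_1)$. Let $\mathsf{N}_F(t)$ be the number of zeros with $t_1<\Re z\leq t$, plus the fixed integer $\mathsf{N}(t_1)+\nu(t_1)$. We have shown that
\begin{equation}\label{eq:MM}
|\mathsf{N}_F(t)-\mathsf{N}(t)|\leq C_2m(t).
\end{equation}

\textbf{3.} Take $L=\lceil C_3\log t\rceil$ admissible points $t<\tau_1<\dots<\tau_L$, spaced by about $10\rho(t)$. The intervals that define the numbers $m(\tau_i)$ are disjoint. We claim that for some $i$,
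\[
C_2m(\tau_i)\leq\sum_{i'>i}m(\tau_{i'}).
\]
Otherwise $m(\tau_L)\geq1$, and the tail sums grow by a factor $1+1/C_2$ at each step. For $C_3$ large this contradicts $\mathsf{N}(t)=\mathcal{O}(t^n)$. For such an $i$, \eqref{eq:MM} gives
\[
\mathsf{N}_F(t)\leq\mathsf{N}_F(\tau_i)\leq\mathsf{N}(\tau_L+4\rho(t)).
\]
The same argument applies to the left of $t$. So $\mathsf{N}_F(t)$ lies between the two values $\mathsf{N}(t\pm Ct^{-\alpha}\log t)$. Labelling the zeros by increasing real part, in agreement with $\mathsf{N}_F$, proves the lemma.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $H_0=H+\Op(q^u)$. By the min-max principle, $|\mu_j^2-\lambda_j^2|\leq\|\Op(q^u)\|$, so $\mu_j=\lambda_j+\mathcal{O}(1/\lambda_j)$. In the variable $z=\lambda^2$, theorem \ref{thm:model} gives $F=H_0-z+\Omega(z)$, with $\|\Omega(z)\|\leq C|z|^{-\epsilon/2}$. For $\Re\lambda$ large, $F$ is invertible when $|\Im z|\geq1$. The image of $\cD$ contains a half strip $\{|\Im z|<2,\ \Re z>C\}$, so lemma \ref{lem:count} applies.

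Thus the zeros of $Z(-i\lambda)$ in $\cD$ with large real part can be labelled so that they equal $\mu_j+\mathcal{O}(\lambda_j^{-1-\epsilon}\log\lambda_j)$. There are no zeros or poles with $\Im\lambda>A$. Since $Z(\bar s)=\overline{Z(s)}$, this proves (III), after decreasing $\epsilon$. Parts (I) and (II) follow.
\end{proof}

\subsection{An example}

In curvature $-1$, a horospherical front has $\Delta\varphi=d$ and $\beta=-(d/2)\varphi$. Hence $q^u=-d^2/2+d^2/4=-d^2/4$, and (III) reads
\[
s_j=i\sqrt{\lambda_j^2-d^2/4}+\mathcal{O}(\lambda_j^{-1-\epsilon}).
\]
So $\Op(q^u)$ is the counterpart, in variable curvature, of the shift by $1/4$ in Selberg's theorem.

\appendix
\section{Regularity of fronts along their rays}\label{app}

The following estimates are variants, with parameters, of those in \cite[Appendix B]{Bon}.

\begin{proof}[Proof of lemma \ref{lem:transport}]
By comparison for the Riccati equation, $U\geq\tanh t$ at $z(t)$, and $U$ stays in a compact set of positive matrices. After a bounded time, its spectrum lies in $[1/2,2k_{max}]$.

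Suppose that $Nu=f$. Differentiate $k\geq1$ times and commute the covariant derivatives. This gives
\[
\nabla_N\nabla^ku+U\cdot\nabla^ku=\nabla^kf+\mathcal{L}(\nabla u,\dots,\nabla^{k-1}u).
\]
Here $U\cdot$ is the sum of the actions of $U$ on the $k$ slots. The map $\mathcal{L}$ is linear, with coefficients polynomial in the derivatives of $\varphi$ and of the curvature. For $u=\varphi$ and $k\geq3$, differentiating $|\nabla\varphi|^2=1$ gives the same equation, with a right-hand side that involves only $\nabla^i\varphi$ for $i<k$.

Differentiating only $k-1$ times expresses each component of $\nabla^ku$ that contains $N$ through terms of lower order. Since $\nabla_NN=0$, the norm $y(t)$ of the remaining, fully transverse, part satisfies
\[
y'\leq-(\tanh t)\,y+|\text{right-hand side}|.
\]
So $y$ is bounded if the right-hand side is, and its eventual bound does not depend on the initial value. As $\vartheta<1$, $y=\mathcal{O}(e^{-\vartheta t})$ if the right-hand side is $\mathcal{O}(e^{-\vartheta t})$. By induction on $k$, we obtain the bounds on $\nabla^k\varphi$, then on $\nabla^k\beta$ and $\nabla^kb$, and the existence of $\cK^j$.

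Now differentiate the equations in $\tau$. For $\alpha\neq0$, $N\partial^\alpha\varphi$ is a combination of products $\br{\nabla\partial^{\alpha'}\varphi,\nabla\partial^{\alpha''}\varphi}$, with $\alpha'+\alpha''=\alpha$ and $\alpha',\alpha''\neq0$. Likewise, $N\partial^\alpha\beta$ is a combination of $\Delta\partial^\alpha\varphi$ and of products $\br{\nabla\partial^{\alpha'}\varphi,\nabla\partial^{\alpha''}\beta}$ with $\alpha'\neq0$. The same holds for $b$, without the first term. By induction on $|\alpha|$, and then on $k$, these right-hand sides and their derivatives are $\mathcal{O}(e^{-\vartheta t})$. This gives the third estimate of the lemma. Integrating along the ray gives the second.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:compare}]
The flow of $N$ expands transverse vectors by at least $\cosh t$. So for $l$ large, each front covers $B(z(l),3)$ with rays that start within distance $Ce^{-l}$ of $z$. Let $y$ lie on such a ray of $w$, starting at $y_0$. Since $|\nabla\varphi'|=1$,
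\[
\varphi'(y)-\varphi(y)\leq\varphi'(y_0)-\varphi(y_0)\leq Ce^{-(j+3)l}.
\]
Exchanging the two fronts bounds $|\varphi-\varphi'|$ in the same way. The backward flow does not expand, so this bound holds on the balls of radius $e^{-l}$ centred on these rays. There, $\varphi-\varphi'$ is bounded in $C^{j+3}$ by lemma \ref{lem:transport}. By interpolation, its first two derivatives are $\mathcal{O}(e^{-(j+1)l})$. Now
\[
N(\beta-\beta')=-\tfrac12\Delta(\varphi-\varphi')-\br{\nabla(\varphi-\varphi'),\nabla\beta'},
\]
and $\beta-\beta'=\mathcal{O}(e^{-(j+1)l})$ at $y_0$. Integrating over a time $\mathcal{O}(l)$ gives $|\beta-\beta'|\leq Ce^{-jl}$, and similarly $|b-b'|\leq Ce^{-jl}$. Finally, $w-w'$ is bounded in $C^{2k}(B(z(l),2))$ by lemma \ref{lem:transport}. Interpolating between $C^0$ and $C^{2k}$ gives the claim.
\end{proof}

\end{document}
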